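\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\dm}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Inc}{\operatorname{Inc}}

\title[Incidence estimates for some complex curves]{Incidence estimates for\\ some families of complex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{incidence estimate, complex curves, band structure, Szemer\'edi--Trotter theorem}
\subjclass[2020]{52C10, 42B10}

\begin{document}
\begin{abstract}
We count incidences between points and complex curves of the form $s\mapsto(s,w+(s^pt^q))$, where $(p,q)$ runs over a staircase. We obtain a bound with the exponents of the corresponding $L^p$ improving estimate. It needs no separation hypothesis and is sharp, up to an arbitrarily small power, for all sizes of the two sets. This answers a question of Huang, Stovall and Tammen for these families, which include the lines in $\C^d$ with directions on the moment curve.
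\end{abstract}
\maketitle

\section{Introduction}
Let $\Delta$ be a nonempty \emph{staircase}, that is, a finite set of pairs of positive integers which, together with $(p,q)$, contains all $(p',q')$ with $1\le p'\le p$ and $1\le q'\le q$. For $t\in\C$ and $w\in\C^\Delta$ we consider the complex curve
\begin{equation}\label{curve}
\big\{(s,z)\in\C\times\C^\Delta:\ z_{pq}=w_{pq}+s^pt^q\ \text{ for all }(p,q)\in\Delta\big\}.
\end{equation}
Given a finite set $P$ of points and a finite set $\Gamma$ of such curves, let $\Inc(P,\Gamma)$ be the number of pairs in $P\times\Gamma$ in which the point lies on the curve. Put
\[
A=1+\sum_{(p,q)\in\Delta}p,\qquad B=1+\sum_{(p,q)\in\Delta}q .
\]

Over the reals, the version of this problem for Lebesgue measure is understood. The measure of the set of incidences is at most a constant times $|P|^{B/(A+B-1)}|\Gamma|^{A/(A+B-1)}$; see \cite{TW,CDSS}. We ask whether the same exponents are correct when $|\cdot|$ is cardinality, as it will be from now on. Our main result says that they are.

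\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C=C(\Delta,\varepsilon)$ such that
\begin{equation}\label{main}
\Inc(P,\Gamma)\le C(|P||\Gamma|)^\varepsilon\Big(|P|^{\frac{B}{A+B-1}}|\Gamma|^{\frac{A}{A+B-1}}+|P|+|\Gamma|\Big).
\end{equation}
The same holds with any field of characteristic zero in place of $\C$.
\end{theorem}

Apart from the factor $(|P||\Gamma|)^\varepsilon$, this is best possible for all values of $|P|$ and $|\Gamma|$ (see Appendix B). When $\Delta$ is a single row the curves are lines, and we obtain the following.

\begin{theorem}\label{thm:lines}
Let $\varepsilon>0$.
\begin{enumerate}[(i)]
\item Let $d\ge2$, let $P\subset\C^d$ be finite, and let $\Gamma$ be a finite set of lines with directions of the form $(1,t,\dots,t^{d-1})$. Then
\[
\Inc(P,\Gamma)\le C_{d,\varepsilon}(|P||\Gamma|)^\varepsilon\Big(|P|^{\frac{d^2-d+2}{d(d+1)}}|\Gamma|^{\frac2{d+1}}+|P|+|\Gamma|\Big).
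\]
\item Let $m\ge1$, take $n\ge2$ complex polynomials of degree at most $m$, and let $h\ge n^\varepsilon$. The number of pairs consisting of a point $t\in\C$ and an $(m-1)$-jet at $t$ shared by at least $h$ of the polynomials is at most
\[
C_{m,\varepsilon}\,n^\varepsilon\big(n^{1+\frac2{m(m+1)}}h^{-1-\frac2m}+nh^{-1}\big).
\]
\end{enumerate}
\end{theorem}

For $\Delta=\{(1,1)\}$, the bound \eqref{main} without the loss is the theorem of Szemer\'edi and Trotter \cite{ST}. It was extended to $\C$ by T\'oth \cite{To} and Zahl \cite{Z1}, and Lewko \cite{Le} recently found a version for arbitrary fields.

The work closest to ours is that of Huang, Stovall and Tammen \cite{HST}. They count intersections between integral curves of two real vector fields which generate a nilpotent Lie algebra and satisfy H\"ormander's condition. For the real curves \eqref{curve} their main term is $(|P||\Gamma|)^{(|\Delta|+1)/(2|\Delta|+1)}$. They ask whether it can be replaced, perhaps with a loss, by the term predicted by the continuous theory, and they identify the obstacle as the lack of a way to use the growth of the Jacobian.

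Theorem \ref{thm:main} answers their question for the vector fields $X_1=\partial_t$ and $X_2=\partial_s+\sum_\Delta ps^{p-1}t^q\partial_{z_{pq}}$. These realize every nonabelian nilpotent Lie algebra on two generators which is graded by the degree in each generator and has abelian derived algebra. Indeed, such a derived algebra is spanned by the elements $(\operatorname{ad}X_1)^{q-1}(\operatorname{ad}X_2)^{p-1}[X_1,X_2]$, and the nonzero ones are indexed by a staircase. We do not settle the question for other Lie algebras, and we do not know whether the loss can be removed.

The lines in Theorem \ref{thm:lines} are those of the restricted X-ray transform of Christ and Erdo\u gan \cite{CE}, which is one of the examples in \cite{HST}. The previous main term over $\mathbb R$ was $(|P||\Gamma|)^{d/(2d-1)}$; for $d=3$ see also Sharir, Solomon and Zlydenko \cite{SSZ}. For the tangencies in part (ii), the polynomial method gives $O(n^{1+1/m})$ for all $h\ge2$, by Ellenberg, Solymosi and Zahl \cite{ESZ} and Zahl \cite{Z2}. Maldague and Ortiz \cite{MO} improved the analogous bound for circles, which corresponds to $m=2$, when the circles are well spaced. Our bound does not cover bounded $h$. A related estimate without separation hypotheses, for the additive energy of planar convex curves, is due to Cushman, Demeter and Wu \cite{CDW}.

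In Section 4 we iterate along a curve and estimate a Jacobian, as in Christ's band structure argument \cite{Ch} and in the form given to it by Chung and Ham \cite{CH} for convolution with measures on complex curves. Our bands and slices are named after two loosely similar ideas in \cite{CH}. The first is that bands of complex parameters can be formed from discs whose radii vary from point to point, in place of gaps between ordered real numbers. The second is the slice argument, in which variables that are bound together in a band are frozen and a Jacobian of Vandermonde type is estimated in the remaining ones.

With counting measure there is no natural radius for a band, and the distances that occur may be spread over arbitrarily many scales. We therefore choose the radii by counting points, and we compare them only with one another. For a suitable size of band, the parameter $t$ of a curve is almost independent of the position of a point on it. Slicing then reduces the problem to one about sums along the moment curve. That problem is solved by a Jacobian estimate together with the incidence bound for a smaller staircase, which closes an induction.

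Several other ingredients have well-known models. Entropy at many scales is used as in Hochman \cite{Ho}, and near independence is found by monotonicity as in Tao \cite{Ta}. Slices of line configurations were turned into sumsets by Bourgain and by Katz and Tao \cite{KT}. Lemma \ref{jaco} is a relative of Linnik's lemma, and induction on the degree is familiar from Vinogradov's mean value theorem \cite{BDG,Wo}. Lemma \ref{list} is the heavy path argument of Sleator and Tarjan \cite{SlT}. None of these works is needed to read the proof.

Section 2 contains notation and the Jacobian estimate. The band structure and slice arguments are carried out in Section 3, and sums along the moment curve are treated in Section 4. The theorems are deduced in Appendix A, and the examples are given in Appendix B.

\section{Dimensions, regions and the Jacobian}

\subsection{Dimensions}
All objects depend on an integer $n\to\infty$, and we pass to subsequences without comment. Finite sets have cardinality $n^{O(1)}$, and implied constants do not depend on $n$. We write $a\lessapprox b$ for $a\le n^{o(1)}b$. A subset $\Omega'\subset\Omega$ is \emph{dense} if $|\Omega'|\gtrapprox|\Omega|$.

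A \emph{label} is a function on a finite set $\Omega$; a tuple of labels is again a label. Given a fixed finite list of labels, which always includes the identity, we call $\Omega$ \emph{regular} if for each tuple $F$ from the list the nonempty fibres of $F$ have the same size up to a factor $n^{o(1)}$.

\begin{lemma}\label{reg}
Every $\Omega$ has a dense regular subset.
\end{lemma}
\begin{proof}
By pigeonholing, choose $\Omega_1\subset\Omega$ with $|\Omega_1|=\vartheta|\Omega|$, $\vartheta\ge(\log n)^{-O(1)}$, on which each tuple $F$ has fibres in $\Omega$ of size between $a_F$ and $2a_F$. At most $|\Omega|/a_F$ fibres of $F$ meet $\Omega_1$. Repeatedly delete any fibre with fewer than $c\vartheta a_F$ remaining elements. If $c$ is small in terms of the number of tuples, at most half of $\Omega_1$ is deleted.
\end{proof}

On a regular set we define
\begin{gather*}
\dm F=\lim\frac{\log|F(\Omega)|}{\log n},\qquad \dm{F\mid G}=\dm{F,G}-\dm G,\\
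\dm{F:F'\mid G}=\dm{F\mid G}-\dm{F\mid F',G}.
\end{gather*}
We say that $G$ \emph{determines} $F$ if $F$ takes $O(1)$ values on each fibre of $G$; in that case $\dm{F\mid G}=0$. The following facts are immediate and will be used freely.
\begin{enumerate}[(D1)]
\item $\dm F$ is the limit of the Shannon entropy of $F$ divided by $\log n$. Hence the chain rule holds, conditioning decreases $\dm{F\mid G}$, and $\dm{F:F'\mid G}$ is symmetric and monotone in $F,F'$.
\item Each nonempty fibre of $G$ is regular, and $F$ takes $n^{\dm{F\mid G}+o(1)}$ values on it.
\item Passing to a dense subset and applying Lemma \ref{reg} again does not change $\dm F$. So we may add labels to the list and pigeonhole among $n^{o(1)}$ alternatives. We always assume regularity for the labels in use.
\item Let $\Omega'$ be a dense subset of the set of $l$-tuples of elements of $\Omega$ lying in a common fibre of $G$. Each coordinate projection of $\Omega'$ is dense in $\Omega$. Hence a label which depends on one coordinate has the same dimension on $\Omega'$ as on $\Omega$.
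\end{enumerate}

\subsection{Regions}
Take a large square, which is a union of four dyadic squares and contains the finite set under discussion, and fill it by Hilbert's curve $\phi$, parametrized by area \cite{Sa}. Then $|\phi(u)-\phi(u')|\lesssim|u-u'|^{1/2}$, the area of the image of an interval is its length, and the images of non-overlapping intervals meet in null sets. Every dyadic subsquare is the image of an interval.

A \emph{region} is the image $J$ of a nondegenerate compact interval. Its \emph{size} $|J|$ is the square root of its area, so $\operatorname{diam}J\lesssim|J|$. We mark a point in each region. A \emph{covering} of a finite set $Z\subset\C$ is a family of regions which come from non-overlapping intervals, together with an assignment of each $z\in Z$ to one region containing it. We discard the regions to which nothing is assigned. The dyadic squares of a given side form a covering, and there are also coverings with one point of $Z$ in each region. We need two properties.
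\begin{enumerate}[(R1)]
\item A set of diameter $O(\ell)$ meets $O(1)$ regions of a covering that have size at least $\ell$. Indeed, each of them contains a region of size exactly $\ell$ which meets the set, and we compare areas.
\item If a covering has at most $n$ regions, it is the last of a sequence of nested coverings of levels $0,\dots,N$, in which level $0$ is a single region and each region has at most $\lceil n^{1/N}\rceil$ children. To see this, group consecutive intervals and take convex hulls. We call this sequence a \emph{tree of depth $N$}.
\end{enumerate}

\subsection{Two geometric lemmas}
We regard $v\in\C^m$ as the functional $v(T^q)=v_q$ on polynomials of degree at most $m$, modulo constants. The moment curve is $\gamma(\tau)=(\tau,\dots,\tau^m)$, so $\gamma'(\tau)(f)=f'(\tau)$. A \emph{plank of shape $(\tau,\theta)$} is a translate of the set
\[
\{v:\ |v((T-\tau)^q)|\lesssim\theta^q\ \text{ for }1\le q\le m\}.
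\]

\begin{lemma}\label{jaco}
There is $C_1=C_1(m)$ with the following property. Let $V_0\supset\dots\supset V_m$ and $W_l\subset V_{l-1}$, $1\le l\le m$, be squares such that $V_l$ and $W_l$ have side $\lambda_l$ and are at distance at least $C_1\lambda_l$. Let $t_0\in V_m$ and $\tau_l,\tau_l'\in W_l$. If $b=\sum_l\pm(\gamma(\tau_l)-\gamma(\tau_l'))$ satisfies $|b((T-t_0)^q)|\lesssim\rho\lambda_m^{q-1}$ for $1\le q\le m$, then $|\tau_l-\tau'_l|\lesssim\rho$ for all $l$.
\end{lemma}
\begin{proof}
Fix $\theta_l\in W_l$, and let $L_l$ be the Lagrange polynomials of degree $m-1$ for these nodes. If $|\zeta-t_0|\le\lambda_m$, then $|\zeta-\theta_p|\lesssim|\theta_l-\theta_p|$ for $p\ne l$. For $p<l$ this holds because $\theta_l,t_0\in V_p$, and for $p>l$ because $\theta_p,t_0\in V_l$. By Cauchy's estimates, $|L_l^{(q-1)}(t_0)|\lesssim\lambda_m^{1-q}$. The $l$-th coefficient of $b$ in the basis $\gamma'(\theta_1),\dots,\gamma'(\theta_m)$ is the value of $b$ on a primitive of $L_l$, and is therefore $O(\rho)$.

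Now $b=\sum_l\pm(\tau_l-\tau_l')a_l$, where $a_l$ is the average of $\gamma'$ over the segment from $\tau'_l$ to $\tau_l$. By Cramer's rule and multilinearity, $\pm(\tau_l-\tau_l')$ is the average of the above coefficient times the Jacobian $\det(\gamma'(\theta_1),\dots,\gamma'(\theta_m))$, divided by the average of the Jacobian. The Jacobian equals $m!\prod_{p<l}(\theta_l-\theta_p)$, and each factor is constant on $\prod_l W_l$ up to a factor $1+O(1/C_1)$. The lemma follows if $C_1$ is large.
\end{proof}

Write $\|z\|=\max(|\mathrm{Re}\,z|,|\mathrm{Im}\,z|)$. The \emph{scale} of $z\neq0$ is the largest power of $2$ not exceeding $\|z\|$.

\begin{lemma}\label{list}
Let $Z\subset\C$ be finite. We can give each $z\in Z$ a list of $O(\log|Z|)$ numbers so that, for distinct $z,z'\in Z$, the scale of $z-z'$ is on the list of $z$ or of $z'$.
\end{lemma}
\begin{proof}
Let $N_z(r)$ be the number of points of $Z$ at $\|\cdot\|$-distance less than $r$ from $z$. List the powers $r$ of $2$ with $N_z(4r)\ge2N_z(r/2)$; there are at most $3\log_2|Z|$ of them. If $z-z'$ has scale $r$, then $N_z(4r)$ and $N_{z'}(4r)$ are both at least $N_z(r/2)+N_{z'}(r/2)$.
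\end{proof}

\section{The band structure for incidences}

Let the rows of $\Delta$ have lengths $m=m_1\ge\dots\ge m_k$, so that $(p,q)\in\Delta$ means $q\le m_p$. With $D(m)=m(m+1)/2$ we have $B=1+\sum_pD(m_p)$. Here we also allow $\Delta$ to be empty.

We regard $z\in\C^\Delta$ as the functional $z(S^pT^q)=z_{pq}$, extended by zero to polynomials in $S$ alone or in $T$ alone. Since $\Delta$ is a staircase, $z$ is defined on $(S-s_0)^p(T-t_0)^q$ for $(p,q)\in\Delta$. Let $R(s,s';t,t')$ be the functional
\[
f\mapsto f(s',t')-f(s,t')-f(s',t)+f(s,t).
\]
For a point $x=(s,z)$ put $\xi(x;s_0,t_0)=z-R(s_0,s;0,t_0)$, and let $\xi_{pq}(x;s_0,t_0)$ be the value of this functional on $(S-s_0)^p(T-t_0)^q$. A change of base point is given by
\begin{equation}\label{base}
\xi(x;s_1,t_1)=\xi(x;s_0,t_0)-R(s_1,s;t_0,t_1)+R(s_0,s_1;0,t_0),
\end{equation}
where the last term does not depend on $x$.

For the induction we need approximate curves. An \emph{arc system of width $\rho\ge0$} is a finite set $\Omega$ of \emph{flags} $\omega=(x,g)$. Here $x=(s,z)$ is a point and $g$ is a symbol, called an \emph{arc}, to which a number $t$ is attached. We require that, for any two flags $(x,g)$, $(x',g)$ with the same arc, $e=z'-z-R(s,s';0,t)$ satisfies
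\begin{equation}\label{arc}
|e((S-s)^p(T-t)^q)|\lesssim|s-s'|^p\rho^q,\qquad(p,q)\in\Delta.
\end{equation}
Incidences with the curves \eqref{curve} form an arc system of width $0$. We have $\xi(x';s_0,t_0)-\xi(x;s_0,t_0)=R(s,s';t_0,t)+e$. Expanding monomials about $(s,t)$, we get
\begin{multline}\label{move}
\xi_{pq}(x';s_0,t_0)-\xi_{pq}(x;s_0,t_0)\\
=\big((s'-s_0)^p-(s-s_0)^p\big)(t-t_0)^q+O\big(\sigma^{p-1}|s-s'|\,\theta^{q-1}\rho\big)
\end{multline}
whenever $|s-s_0|,|s'-s_0|\lesssim\sigma$ and $|t-t_0|,\rho\lesssim\theta$.

Fix coverings of the values of $s$ and of $t$. Let $I$ and $J$ be the regions assigned to a flag, with marked points $s_I$ and $t_J$. The \emph{cell} of the flag is the label
\[
\cC=\Big(I,\ J,\ \big(\big[\,|I|^{-p}|J|^{-q}\,\xi_{pq}(x;s_I,t_J)\big]\big)_{(p,q)\in\Delta}\Big),
\]
where $[\,\cdot\,]$ denotes rounding to a nearest Gaussian integer. The main estimate is the following.

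\begin{lemma}\label{cells}
Let $\Omega$ be a regular arc system of width $\rho$. Suppose that $|J|\ge\rho$ for all flags and that $\dm{I\mid g}>0$. Then $\dm\cC\ge B\dm{J\mid x}$.
\end{lemma}

It is proved together with a statement about the moment curve.

\begin{lemma}\label{sums}
Let $\cT$ be a $\delta$-separated subset of a fixed disc, with $|\cT|=n^{\kappa+o(1)}$, and let $X,Y\subset\C^m$ be nonempty finite sets. Suppose that for each $\tau\in\cT$ we have a vector $v_\tau=\gamma(\tau)+O(\delta^{m+1})$ and a set $X_\tau\subset X$ with
\[
X_\tau+v_\tau\subset Y,\qquad |X_\tau|\gtrapprox n^{-E}(|X|+|Y|).
\]
Let $\theta:\cT\to(0,\infty)$ be such that any disc, of radius $\ell$ say, contains $O(1)$ points $\tau$ with $\theta(\tau)\ge\ell$. If each $X_\tau$ is covered by $\lessapprox n^\mu$ planks of shape $(\tau,\theta(\tau))$, then
\[
\mu\ge D(m)\kappa-C_mE,
\]
where $C_m$ depends only on $m$.
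\end{lemma}

For $\Delta=\emptyset$, Lemma \ref{cells} says that $\dm{I,J}\ge\dm{J\mid x}$, which is trivial. In Section 4 we deduce Lemma \ref{sums} in dimension $m$ from Lemma \ref{cells} for a single row of length $m-1$. In the rest of this section we deduce Lemma \ref{cells}, for nonempty $\Delta$, from Lemma \ref{sums} in dimensions at most $m_1$. Both lemmas then follow by induction.

Replacing $n$ by a power of itself, we may assume $|\Omega|\le n$, so that all dimensions are at most $1$. Put $\alpha=\dm{J\mid x}$ and $\beta=\dm{I\mid g}>0$; we may assume $\alpha>0$. Fix $0<\varepsilon<\alpha/2$ and a large integer $N$. By (R2), extend the covering for $t$ to a tree of depth $N$, and the covering for $s$ to a tree of depth $N^3$. Let $J_i$ and $I_j$ be the regions of a flag at levels $i$ and $j$, and let $\cC(i,j)$ be the corresponding cell. Then:
\begin{enumerate}[(C1)]
\item $\cC(i',j')$ determines $\cC(i,j)$ when $i'\ge i$ and $j'\ge j$, by \eqref{base} and the binomial theorem;
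\item $\cC(i,j)$ is a function of $(x,J_i)$;
\item $(g,I_j)$ determines $\cC(i,j)$, by \eqref{move}.
\end{enumerate}

Put $\alpha_i=\dm{J_i\mid x}$ and $\beta_j=\dm{I_j\mid g}$. A \emph{$t$-window} $[i,i']$ has \emph{mass} $\alpha_{i'}-\alpha_i$ and, at each flag, \emph{length} $\log(|J_i|/|J_{i'}|)$. We define $s$-windows in the same way from $\beta_j$ and $I_j$. A single step $[i,i+1]$ has mass at most $N^{-1}$, and a single step $[j,j+1]$ has mass at most $N^{-3}$. A window is \emph{charged} if its mass is positive.

By pigeonholing we may assume that the lengths of all windows, together with the number $\log\log n$, are ordered in the same way at all flags. It now makes sense to say that one window is longer than another. A charged window has length greater than $\log\log n$, since a region contains at most $(\log n)^2$ regions of a covering which are smaller by a factor of at most $\log n$.

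\begin{lemma}\label{cross}
If an $s$-window is no longer than each of $h\ge2$ non-overlapping charged $t$-windows, then its mass is at most $2/(h-1)$. The same holds with $s$ and $t$ exchanged.
\end{lemma}
\begin{proof}
Let $i^-<i<i'$ with $\alpha_{i^-}<\alpha_i$, and suppose that $[j,j']$ is no longer than $[i,i']$. We claim that
\begin{equation}\label{cross1}
\dm{\cC(i',j)\mid\cC(i^-,j)}\ge\beta_{j'}-\beta_j.
\end{equation}
Consider the pairs of flags $\omega=(x,g)$, $\omega'=(x,g')$ with the same $J_{i^-}$ and with $|t-t'|\ge C|J_i(\omega)|$, where $C$ is a large constant. They are dense among all pairs with the same $(x,J_{i^-})$. Indeed, each fibre of $(x,J_{i^-})$ is spread evenly over a positive power of $n$ regions $J_i$, and by (R1) each of the smaller half of these regions is far from all but $O(1)$ of the larger half.

Take two such pairs, at points $x$ and $\tilde x$, with the same $g'$ and the same cell $\cC(i',j)(\omega)$. Applying \eqref{move} with $p=q=1$ to the arc $g'$ gives $|s-\tilde s||J_i|\lesssim|I_j||J_{i'}|$. By hypothesis, the regions $I_{j'}$ of both points have size at least $|I_j||J_{i'}|/|J_i|$. So by (R1) the label $(g',\cC(i',j)(\omega))$ determines $I_{j'}$. By (C2) and (C3), $(g',I_j)$ determines $\cC(i^-,j)(\omega)$. Therefore
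\[
\dm{\cC(i',j)\mid\cC(i^-,j)}\ge\dm{\cC(i',j)(\omega)\mid g',I_j}\ge\dm{I_{j'}\mid g',I_j},
\]
and this is \eqref{cross1} by (D4).

Now list the $h$ windows in increasing order. Apply \eqref{cross1} to each of them except the first, taking $i^-$ to be the start of the preceding one. The intervals $[i^-,i']$ cover each step at most twice, so by (C1) the left sides add up to at most $2$. This proves the first assertion.

For the second it is enough, in the same way, to prove
\begin{equation}\label{cross2}
\dm{\cC(i,j')\mid\cC(i,j^-)}\ge\alpha_{i'}-\alpha_i
\end{equation}
when $j^-<j<j'$, $\beta_{j^-}<\beta_j$, and $[i,i']$ is no longer than $[j,j']$. We use the pairs $\omega=(x,g)$, $\omega'=(x',g)$ with the same $I_{j^-}$ and with $|s-s'|\ge C|I_j(\omega)|$. These are dense as before. Take two such pairs, on arcs with parameters $t$ and $\tilde t$, with the same $x'$ and the same cell $\cC(i,j')(\omega)$. Subtracting the two instances of \eqref{move} with $p=q=1$, we find
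\[
|t-\tilde t||s-s'|\lesssim|I_{j'}||J_i|+\rho|s-s'|.
\]
So $|t-\tilde t|\lesssim|J_i||I_{j'}|/|I_j|+\rho$, and both terms are at most the size of either region $J_{i'}$. By (R1), $(x',\cC(i,j')(\omega))$ determines $J_{i'}$. By (C2) and (C3), $(x',J_i)$ determines $\cC(i,j^-)(\omega)$. Thus the left side of \eqref{cross2} is at least $\dm{J_{i'}\mid x',J_i}=\alpha_{i'}-\alpha_i$.
\end{proof}

\subsection{The band structure argument}
A \emph{band of level $j$} is a fibre of $(g,I_j)$. It consists of the points of one arc whose first coordinates lie in one region. The next lemma selects a level at which knowing a point much more precisely than its band reveals almost nothing further about $t$. Put $L=k+m+1$.

\begin{lemma}\label{band}
For $N$ large there are integers $r\le C_2$ and $K\ge N/C_2$, with $C_2=C_2(\Delta,\beta,\varepsilon)$, a label $H\ge\log\log n$ which depends only on $t$, a set $\cU$ of $t$-levels, a level $i^+>i$ for each $i\in\cU$, and $s$-levels $j<j^+$, such that the following hold.
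\begin{enumerate}[(i)]
\item The steps $[i,i+1]$, $i\in\cU$, have length at most $H$ and total mass at least $\alpha-2\varepsilon-r/N$. The windows $[i,i^+]$ cover each step at most $r$ times.
\item The step $[j,j+1]$ is charged and has length at most $H$. The window $[j,j^+]$ has length greater than $LH$, and it is shorter than each $[i,i^+]$, $i\in\cU$.
\item With $w_i(j)=\dm{J_{i^+}\mid\cC(i,j)}$ we have
\[
\dm{I_{j^+}\mid I_j}\le\frac3K,\qquad\sum_{i\in\cU}\big(w_i(j)-w_i(j^+)\big)\le\frac{3r}K.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
{\sl Step 1.} Call a $t$-step \emph{active} if its mass is at least $\varepsilon/N$. The active steps have total mass at least $\alpha-\varepsilon>\varepsilon$, so there are at least $M=\lfloor\varepsilon N\rfloor$ of them. Let $H$ be the length of the $M$-th longest. By Lemma \ref{cross}, an $s$-window of length at most $H$ has mass at most $2/(M-1)$. By the same lemma, at most $2N/\varepsilon+1$ charged $s$-steps are longer than $H$. Their total mass tends to $0$ as $N\to\infty$.

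{\sl Step 2.} Starting from level $0$, find the first charged step $[j,j+1]$ of length at most $H$. From $j$ make $L$ successive jumps, each to the first level at which the jump has length greater than $H$, and call the last level $j^+$. Then repeat the procedure starting from $j^+$, for as long as possible.

A jump is a window of length at most $H$ followed by one step. So each window $[j,j^+]$ has mass at most $L(2/(M-1)+N^{-3})$, and the same is true of a last attempt that runs out of levels. All other mass belongs to the charged steps longer than $H$. Hence we obtain at least $2K$ non-overlapping charged windows, where $K=\lfloor c\beta\varepsilon N\rfloor$ and $c=c(\Delta)>0$. We keep $2K$ of them and call the $K$ shortest the \emph{candidates}.

{\sl Step 3.} Let $r$ be the least integer with $r\varepsilon/N>2/(K-1)$. Let $\cU$ be the set of starting levels of the active steps, omitting the $M$ longest and the last $r$. For $i\in\cU$ let $i^+$ be the start of the $r$-th active step after $[i,i+1]$. Then (i) holds. The window $[i,i^+]$ has mass greater than $2/(K-1)$, so by Lemma \ref{cross} it is longer than every candidate. Thus every candidate satisfies (ii).

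By (C1), $\sum_{\cU}w_i(j)$ is nonincreasing in $j$, and it is at most $\sum_\cU\dm{J_{i^+}\mid J_i}\le r$. Also $\dm{I_j}$ is nondecreasing and at most $1$. Hence each inequality in (iii) fails for fewer than $K/3$ candidates, and some candidate satisfies both.
\end{proof}

\subsection{The slice argument}
We now freeze the first coordinates of $k+1$ points of a band. Consider the tuples of flags $\omega_l=(x_l,g)$, $0\le l\le k$, in a common band of level $j$, whose first coordinates $s_l$ are pairwise at distance at least $e^{-H}|I_j|$. By Lemma \ref{band}(ii), a band is spread evenly over a positive power of $n$ regions $I_{j+1}$, each of size at least $e^{-H}|I_j|$. So by (R1) these tuples are dense among all tuples in a common band. Put
\[
\lambda=\big(I_{j^+}(\omega_l)\big)_{l=0}^k,\qquad\delta=\max_l\big(|I_{j^+}(\omega_l)|/|I_j|\big)^{1/L},
\]
and let $\sigma_l$ be the marked point of $I_{j^+}(\omega_l)$. The numbers $\delta$ and $\sigma_l$ are functions of $\lambda$. Lemma \ref{band} gives $\delta\le e^{-H}\le1/\log n$ and
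\begin{gather}
|s_l-\sigma_l|\lesssim\delta^L|I_j|,\qquad\delta|I_j|\lesssim|\sigma_l-\sigma_{l'}|\lesssim|I_j|\quad(l\ne l'),\label{ssize}\\
\rho\le|J_{i^+}|\le\delta^L|J_i|,\qquad|J_{i+1}|\ge\delta|J_i|\quad(i\in\cU).\label{tsize}
\end{gather}

For $1\le p\le k$ define the Newton polynomials
\[
\nu_p(S)=\prod_{l<p}\frac{S-\sigma_l}{\sigma_p-\sigma_l}.
\]
Then $\nu_p(\sigma_l)=0$ for $l<p$ and $\nu_p(\sigma_p)=1$. We keep only the tuples for which $|\nu_p(\sigma_l)|\le1$ for all $p,l$. Every tuple has a permutation with this property: choose $\sigma_p$ successively so as to maximize $\prod_{l<p}|\sigma_p-\sigma_l|$. We work on a dense regular subset of these tuples, to which (D4) applies, and we write $\cC_l$ for the cells of $\omega_l$.

For each $t$-level $i$ let $u^l_p(i)\in\C^{m_p}$ have the coordinates
\[
u^l_{pq}(i)=\xi(x_l;\sigma_0,t_{J_i})\Big(\nu_p(S)\Big(\frac{T-t_{J_i}}{|J_i|}\Big)^q\Big),\qquad1\le q\le m_p.
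\]
Let $Z^l_p(i)$ be $u_p^l(i)$ rounded to the Gaussian integer multiples of $\delta^{m+1}$, and put $Z^l(i)=(Z_p^l(i))_p$. The sliced cells are
\[
\cQ_i=\big(\lambda,\ J_i,\ [u^0_1(i)],\dots,[u_k^0(i)]\big).
\]

\begin{lemma}\label{slice}
\begin{enumerate}[(a)]
\item $(\lambda,\cC_l(i,j^+))$ determines $Z^l(i)$, and $\cQ_i$ determines $\cC_0(i,j)$.
\item With $\theta=|J_{i+1}|/|J_i|$ and $\tau'=(t_{J_{i+1}}-t_{J_i})/|J_i|$ we have
\[
\theta^q\,u^0_{pq}(i+1)=u^0_p(i)\big((T-\tau')^q\big)+O(\delta^{m+1}).
\]
In particular, $\cQ_{i+1}$ determines $\cQ_i$.
\item If $i\in\cU$ and $\tau=(t_{J_{i^+}}-t_{J_i})/|J_i|$, then
\[
u^l_p(i)-u^0_p(i)=\nu_p(\sigma_l)\gamma(\tau)+O(\delta^{m+1}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{ssize}, the coefficients of $\nu_p$ in powers of $(S-\sigma_l)/|I_j|$ are $O(\delta^{-k})$. Conversely, $((S-\sigma_0)/|I_j|)^p$ is a combination of $\nu_1,\dots,\nu_p$ with bounded coefficients. By \eqref{base}, changing only the first coordinate of the base point changes $\xi$ by a constant. Since $|I_{j^+}|/|I_j|\le\delta^L$ and $L-k=m+1$, this gives (a).

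We also get $\nu_p(s_l)=\nu_p(\sigma_l)+O(\delta^{m+1})$. Part (b) follows from \eqref{base}, because the term $R(\sigma_0,s_0;t_{J_i},t_{J_{i+1}})$ contributes $O(|\nu_p(s_0)|)$. By \eqref{move}, the $q$-th coordinate of the left side in (c) is
\[
\big(\nu_p(s_l)-\nu_p(s_0)\big)\Big(\frac{t-t_{J_i}}{|J_i|}\Big)^q+O\big(\delta^{-k}\rho/|J_i|\big),
\]
so (c) follows from \eqref{tsize}.
\end{proof}

For $i\in\cU$ put
\[
E_i=w_i(j)-w_i(j^+)+\sum_{l=0}^k\Big(\dm{\lambda\mid\cC_l(i,j^+)}-\dm{\lambda\mid\cC_l(i^+,j^+)}\Big).
\]
The gain from one step is the content of the next lemma.

\begin{lemma}\label{step}
For $i\in\cU$ we have $\dm{\cQ_{i+1}\mid\cQ_i}\ge B\dm{J_{i+1}\mid\cQ_i}-CE_i$, where $C=C(\Delta)$.
\end{lemma}

Before proving it, let us see that it implies the main estimate.

\subsubsection*{Proof of Lemma \ref{cells}}
By Lemma \ref{band}(iii), $\dm{\lambda\mid I_{j^+}(\omega_l)}\le3k/K$. By Lemma \ref{band}(i) and (iii) and telescoping in $i$, it follows that $\sum_\cU E_i\le Cr/K$. Since $\cQ_i$ is a function of $(x_0,J_i,\lambda)$,
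\[
\dm{J_{i+1}\mid\cQ_i}\ge\alpha_{i+1}-\alpha_i-\big(\dm{\lambda\mid x_0,J_i}-\dm{\lambda\mid x_0,J_{i+1}}\big).
\]
The terms in parentheses are nonnegative and add up to at most $\dm{\lambda\mid x_0}\le3k/K$. By (C1) and Lemma \ref{slice}(a), $\lambda$ and the cell $\cC$ of $\omega_0$ determine $\cQ_N$. Hence
\[
\dm\cC\ge\dm{\cQ_N\mid\lambda}\ge\sum_{i\in\cU}\dm{\cQ_{i+1}\mid\cQ_i}\ge B\Big(\alpha-2\varepsilon-\frac rN-\frac{3k}K\Big)-\frac{Cr}K.
\]
Let $N\to\infty$ and then $\varepsilon\to0$. \qed

\subsubsection*{Proof of Lemma \ref{step}}
We omit $i$ from $u^l_p(i)$ and $Z^l_p(i)$, and write $J^+=J_{i^+}$. By Lemma \ref{slice}(a), $\dm{J^+\mid\cQ_i}\le w_i(j)$. By parts (a) and (c), $(\lambda,\cC_l(i,j^+))$ determines $(\cQ_i,Z^l)$. Since $\cC_l(i^+,j^+)$ determines both $\cC_l(i,j^+)$ and $J^+$,
\[
\dm{J^+\mid\cQ_i,Z^l}\ge w_i(j^+)-\dm{\lambda\mid\cC_l(i,j^+)}+\dm{\lambda\mid\cC_l(i^+,j^+)}.
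\]
Therefore
\begin{equation}\label{indep}
\dm{J^+:Z^l\mid\cQ_i}\le E_i,\qquad0\le l\le k.
\end{equation}

Fix a row $p$ and let $G_p=(\cQ_i,Z^0_{p+1},\dots,Z^0_k)$. Taking $l=p$ in Lemma \ref{slice}(c), we see that
\begin{equation}\label{diff}
Z^p_p-Z^0_p=\gamma(\tau)+O(\delta^{m+1}),\qquad Z^p_{p'}-Z^0_{p'}=O(\delta^{m+1})\quad(p'>p).
\end{equation}
In particular, each of $(\cQ_i,Z^0)$ and $(\cQ_i,Z^p)$ determines $G_p$. So \eqref{indep} gives
\begin{gather*}
\dm{J^+:Z^0_p\mid G_p}\le E_i,\qquad\dm{J^+:Z^p_p\mid G_p}\le E_i,\\
\kappa_p:=\dm{J_{i+1}\mid G_p}\ge\dm{J_{i+1}\mid\cQ_i}-E_i.
\end{gather*}

Take a fibre of $G_p$, on which $\delta$ is constant. Let $X$ and $Y$ be the sets of values of $Z^0_p$ and $Z^p_p$ on it. In each region $J_{i+1}$ that occurs, choose one region $J^+$ that occurs. Let $\tau$ be the corresponding number from Lemma \ref{slice}(c), and put $\theta(\tau)=|J_{i+1}|/|J_i|\ge\delta$. By (R1), $\theta$ has the property required in Lemma \ref{sums}, and a fixed proportion of these $\tau$ form a $\delta$-separated set $\cT$. It has $n^{\kappa_p+o(1)}$ elements.

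For a given $J^+$, the difference $Z_p^p-Z_p^0$ takes $O(1)$ values, by \eqref{diff}. So $Z_p^0$ and $Z_p^p$ take comparably many values, and this number is $\gtrapprox n^{-E_i}(|X|+|Y|)$. Choosing the difference $v_\tau$ which occurs with the most values of $Z_p^0$, we obtain a set $X_\tau$ as in Lemma \ref{sums}. By Lemma \ref{slice}(b), and since $|\tau-\tau'|\lesssim\theta(\tau)$, each value of $[u^0_p(i+1)]$ confines $Z^0_p$ to a plank of shape $(\tau,\theta(\tau))$. Lemma \ref{sums} in dimension $m_p$ now yields
\begin{equation}\label{row}
\dm{[u^0_p(i+1)]\mid G_p,J_{i+1}}\ge D(m_p)\dm{J_{i+1}\mid\cQ_i}-CE_i.
\end{equation}

Finally, by Lemma \ref{slice}(b) and $\theta\ge\delta$, the label $(G_p,J_{i+1})$ determines $[u^0_{p'}(i+1)]$ for all $p'>p$. We expand $\dm{\cQ_{i+1}\mid\cQ_i}$ by the chain rule, revealing first $J_{i+1}$ and then the rows $k,k-1,\dots,1$. The first term is $\dm{J_{i+1}\mid\cQ_i}$, and the term for row $p$ is at least the left side of \eqref{row}. Since $B=1+\sum_pD(m_p)$, the lemma follows. \qed

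\section{Sums along the moment curve}

In this section we prove Lemma \ref{sums} in dimension $m$, assuming Lemma \ref{cells} for the staircase $\{(1,q):1\le q\le m-1\}$. For this staircase $B=1+D(m-1)$. Below, $C$ depends only on $m$.

Fix $\eta>0$ and put $u=(2m+8)E+\eta$. It suffices to prove $\mu\ge D(m)\kappa-Cu$. Since $\mu\ge0$, we may assume $\kappa>(m+3)u$; in particular $\delta\to0$. We may also assume that $\cT$ lies in a dyadic unit square $U_0$, and that all the sets $X_\tau$ have the same size $(|X|+|Y|)/K$, where $K=n^{E+o(1)}$.

\medskip
{\sl Step 1. The set $\cT$ has few scales.}
Say that distinct $\tau,\tau'\in\cT$ are \emph{linked} if $|X_\tau\cap X_{\tau'}|\ge(|X|+|Y|)/(5K^2)$. By inclusion and exclusion, any $\lceil2K\rceil$ elements of $\cT$ contain a linked pair.

Apply Lemma \ref{list} to the first coordinates of the points of $Y$. For a linked pair and $x\in X_\tau\cap X_{\tau'}$, the scale of the first coordinate of $v_\tau-v_{\tau'}$ is on the list of $x+v_\tau$ or of $x+v_{\tau'}$. So this scale is on the lists of at least $|Y|/(10K^2)$ points of $Y$, and there are only $O(K^2\log n)$ such scales. Each is comparable to $|\tau-\tau'|$. Let $\Sigma$ consist of the scales of $\tau-\tau'$ for linked pairs, the number $1$, and the power of $2$ in $(\delta/4,\delta/2]$. Then $|\Sigma|\lessapprox n^{2E}$.

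The half-open dyadic squares which meet $\cT$ and have side in $\Sigma$ form a tree, whose leaves contain one point each. A node has at most $9\lceil2K\rceil$ children. Otherwise, if $\ell>\ell'$ are the sides of the node and of its children, we could choose $\lceil2K\rceil$ points whose differences have scales strictly between $\ell'$ and $\ell$, and no two of them would be linked.

Put $e_l=\kappa-lu$ for $0\le l\le m$, and $e_{m+1}=2u$, $e_{m+2}=u$. For $1\le l\le m+2$ let $U_l(\tau)$ be the largest node which contains $\tau$ and has at most $n^{e_l}$ points of $\cT$. Its parent has more than $n^{e_l}$ points, and there are at most $|\Sigma||\cT|n^{-e_l}$ such parents. So $U_l$ takes $\lessapprox n^{\kappa-e_l+3E}$ values. By pigeonholing, there is $\cT'\subset\cT$ with $|\cT'|\gtrapprox n^{\kappa-2(m+2)E}$ on which each $U_l$ has a constant side $\lambda_l\gtrsim\delta$.

We work on a dense regular subset of the set of \emph{edges} $(x,\tau)$, $\tau\in\cT'$, $x\in X_\tau$. The endpoints of an edge are $x$ and $y=x+v_\tau$. By the above,
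\[
e_l-(2m+7)E\le\dm{\tau\mid U_l}\le e_l\qquad(0\le l\le m+2),
\]
and $\dm{U_l}\le Cu$ for $l\le m$. The hypothesis on $|X_\tau|$ gives $\dm{\tau:x}\le E$ and $\dm{\tau:y}\le E$. Hence, if $z$ is either of the labels $x$, $y$,
\begin{align}
\dm{U_{l+1}\mid U_l,z}&\ge\eta&&(0\le l\le m+1),\label{branch}\\
\dm{U_{m+1}\mid U_l,z}&\ge\kappa-Cu&&(0\le l\le m).\label{many}
\end{align}
Each square $U_{m+2}$ contains $\gtrapprox n^\eta$ values of $\tau$, of which only $O(1)$ have $\theta(\tau)\ge\lambda_{m+2}$. We discard the latter. Put $\rho=\lambda_{m+1}$.

\medskip
{\sl Step 2. Iterating along the curve.}
With $t_0$ the centre of $U_m$, define the label
\[
\cD=\Big(U_m,\ \big(\big[\rho^{-1}\lambda_m^{1-q}\,x((T-t_0)^q)\big]\big)_{q=1}^m\Big).
\]
We claim that
\begin{equation}\label{outer}
\dm\cD\ge m\kappa-Cu.
\end{equation}
We construct walks $z_0,\dots,z_m$ along edges, alternating between $X$ and $Y$, from a fixed vertex $z_0$ chosen so that $z_m\in X$. Let $V_0=U_0$, and suppose that $z_{l-1}$ is an endpoint of an edge whose parameter lies in a square $V_{l-1}$ of side $\lambda_{l-1}$. By \eqref{many}, such edges at $z_{l-1}$ meet $\gtrapprox n^{\kappa-Cu}$ squares $U_{m+1}$. We select one edge for each of these squares, and follow any one of the selected edges. Let $\tau_l$ be its parameter, $z_l$ its other endpoint, and $W_l=U_l(\tau_l)$. By \eqref{branch}, the edges at $z_l$ meet $\gtrapprox n^\eta$ squares of side $\lambda_l$ inside $V_{l-1}$. Let $V_l$ be one of them at distance at least $C_1\lambda_l$ from $W_l$.

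After fixing all the $V_l$ and $W_l$ by pigeonholing, we have $\gtrapprox n^{m\kappa-Cu}$ walks with distinct sequences $(U_{m+1}(\tau_l))_{l=1}^m$. Each of them ends at the point $x$ of an edge with $U_m=V_m$. Suppose that two of these edges have the same value of $\cD$. Since $\delta^{m+1}\lesssim\rho\lambda_m^{m-1}$, Lemma \ref{jaco} applies and shows that the parameters of the two walks differ by $O(\rho)$. So each value of $\cD$ accounts for $O(1)$ walks, which proves \eqref{outer}.

\medskip
{\sl Step 3. The short arcs.}
We turn the edges into an arc system for the row of length $m-1$. Identify $x\in\C^m$ with the point $(s,z)$, where $s=x_1$ and $z_{1q}=x_{q+1}/(q+1)$. A direct computation shows that, for any base point $(s_0,t)$,
\[
\xi_{1q}(x;s_0,t)=\tfrac1{q+1}\,x\big((T-t)^{q+1}\big)+\text{const}.
\]
Let the arc of an edge be $g=(y,U_{m+1})$, with $t$ the centre of $U_{m+1}$. For two edges on the same arc and $1\le q\le m$,
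\begin{equation}\label{short}
(x'-x)\big((T-t)^q\big)=(\tau-t)^q-(\tau'-t)^q+O(\delta^{m+1}).
\end{equation}
If the edges are distinct, then $|s-s'|\sim|\tau-\tau'|\ge\delta$, and \eqref{short} is $O(\rho^{q-1}|s-s'|)$. So \eqref{arc} holds with width $\rho$. It also follows that $g$ determines $\cD$.

Cover the values of $s$ by the dyadic squares $I$ of side $\lambda_{m+2}$, and take $J=U_{m+1}$. Given $y$, the labels $I$ and $U_{m+2}$ determine each other. By \eqref{branch} and \eqref{many},
\[
\dm{I\mid g,\cD}\ge\eta,\qquad\dm{J\mid x,\cD}=\dm{U_{m+1}\mid x,U_m}\ge\kappa-Cu.
\]
Lemma \ref{cells}, applied to a fibre of $\cD$, gives
\begin{equation}\label{inner}
\dm{\cC\mid\cD}\ge(1+D(m-1))\kappa-Cu.
\end{equation}

Finally, let the label $F$ record $\tau$ and one of the planks covering $X_\tau$ which contains $x$. Then $\dm F\le\kappa+\mu$. Two edges with the same $F$ satisfy $|(x'-x)((T-\tau)^q)|\lesssim\lambda_{m+2}^q$, and hence $|(x'-x)((T-t)^q)|\lesssim\lambda_{m+2}\rho^{q-1}$. So $F$ determines both $\cC$ and $\cD$. Adding \eqref{outer} and \eqref{inner}, we obtain
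\[
\kappa+\mu\ge\big(m+1+D(m-1)\big)\kappa-Cu=\big(1+D(m)\big)\kappa-Cu.
\]
This proves Lemma \ref{sums} and closes the induction. \qed

\appendix
\section{Proof of Theorems \ref{thm:main} and \ref{thm:lines}}

Let $\Omega$ be a regular set of incidences $\omega=(x,y)$, where $x=(s,z)$ is a point and $y=(t,w)$ is a curve \eqref{curve}. Suppose that $|\Omega|\le n$, and that $\alpha=\dm{t\mid x}$ and $\beta=\dm{s\mid y}$ are positive. We first show that
\begin{equation}\label{two}
\dm\omega\ge B\alpha+A\beta.
\end{equation}

Take trees of depth $N$ for $s$ and for $t$, whose last levels have one value in each region. Let $j$ be the first level with $\dm{I_j\mid y}>0$, and let $i$ be the last level with $\dm{J_i\mid x}<\alpha$. Then $\dm{I_j\mid y}\le1/N$ and $\dm{J_i\mid x}\ge\alpha-1/N$. Lemma \ref{cells}, with $\rho=0$, $g=y$ and the coverings $I_j$, $J_i$, gives
\[
\dm{\cC(i,j)}\ge B(\alpha-1/N).
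\]
By (C2) and (C3),
\[
\dm{t\mid x,\cC(i,j)}=\dm{t\mid x,J_i}>0,\qquad\dm{s\mid y,\cC(i,j)}=\dm{s\mid y,I_j}\ge\beta-1/N.
\]
The incidence relation can also be written as $-w_{pq}=-z_{pq}+t^qs^p$. So we may regard $(t,-w)$ as a point and $(s,-z)$ as a curve for the transposed staircase, for which $A$ takes the place of $B$. We apply Lemma \ref{cells} in this way to a fibre of $\cC(i,j)$, with the finest coverings. As the resulting cell is a function of $\omega$, we get
\[
\dm{\omega\mid\cC(i,j)}\ge A(\beta-1/N).
\]
Adding the two estimates and letting $N\to\infty$ gives \eqref{two}.

Now suppose that \eqref{main} fails for some $\varepsilon>0$. Then there is a sequence of pairs $P,\Gamma$ with $n=\Inc(P,\Gamma)\to\infty$ which violate it with $C=1$. Since $n\le|P||\Gamma|$, we have
\[
|P|,|\Gamma|\le n^{1-\varepsilon},\qquad|P|^B|\Gamma|^A\le n^{(1-\varepsilon)(A+B-1)}.
\]
Let $\Omega$ be a dense regular set of incidences. Then $\dm\omega=1$, $\alpha=1-\dm x\ge\varepsilon$ and $\beta=1-\dm y\ge\varepsilon$. So \eqref{two} gives $B\dm x+A\dm y\ge A+B-1$, a contradiction. This proves Theorem \ref{thm:main} over $\C$. A finite configuration over a field of characteristic zero is defined over a finitely generated subfield, which embeds in $\C$, so the last assertion follows too.

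Theorem \ref{thm:lines}(i) is the case $\Delta=\{(1,q):1\le q\le d-1\}$, in which $A=d$ and $B=1+d(d-1)/2$. For part (ii), the polynomials with a given $(m-1)$-jet at $t$ form a line in $\C^{m+1}$ with direction $(T-t)^m$. After a diagonal change of coordinates this direction is $(1,t,\dots,t^m)$. Let $\Gamma$ be the set of these lines which contain at least $h$ of the given polynomials, so that $|\Gamma|\le n^2$. Part (i), with $d=m+1$ and $\varepsilon/9$ in place of $\varepsilon$, gives
\[
h|\Gamma|\lesssim n^{\varepsilon/3}\Big(n^{\frac{m^2+m+2}{(m+1)(m+2)}}|\Gamma|^{\frac2{m+2}}+n+|\Gamma|\Big).
\]
For large $n$ the last term is absorbed, because $h\ge n^\varepsilon$. Solving for $|\Gamma|$ gives the stated bound. \qed

\section{The necessary conditions}

Let $R_1,R_2$ be positive integers. Let $P$ consist of the integer points with $1\le s\le R_1$ and $1\le z_{pq}\le2R_1^pR_2^q$. Let $\Gamma$ consist of the curves with integer parameters $1\le t\le R_2$ and $1\le w_{pq}\le R_1^pR_2^q$. Each curve contains $R_1$ points of $P$, so
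\[
|P|\sim R_1^AR_2^{B-1},\qquad|\Gamma|=R_1^{A-1}R_2^B,\qquad\Inc(P,\Gamma)=R_1^AR_2^B.
\]

Given sizes $M_1$ and $M_2$, put $M=(M_1^BM_2^A)^{1/(A+B-1)}$. If $M$ exceeds a large multiple of $M_1+M_2$, take $R_1$ and $R_2$ to be the integer parts of small multiples of $M/M_2$ and $M/M_1$. Then $|P|\le M_1$, $|\Gamma|\le M_2$ and $\Inc(P,\Gamma)\gtrsim M$. Otherwise $M\lesssim M_1+M_2$, and we obtain $\max(M_1,M_2)$ incidences by putting all the points on one curve or all the curves through one point. Thus, for all sizes, \eqref{main} is sharp up to the factor $(|P||\Gamma|)^\varepsilon$, even for integer configurations.

\end{document}
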